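% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1 \NoRunningHeads
\topmatter
\title
A converse to Rudolph's theorem \\ on extensions of Bernoulli shifts
\endtitle

\abstract Let $T$ be an ergodic probability preserving action of a compactly
generated locally compact second countable group. It is shown that $T$ is distal
if and only if every $K$ skew product over a Bernoulli shift with fiber $T$ is
Bernoulli. The necessity of distality is proved for Bernoulli actions of all
countably infinite amenable groups: if $T$ is not distal then some {\it bounded}
cocycle determines a skew product which has completely positive entropy and is
not a factor of an ergodic action given in advance.
\endabstract
\endtopmatter

\document

\head 0. Introduction
\endhead

Let a countably infinite amenable group $\Gamma$ act by measure preserving
transformations on a standard probability space $(X,\mu)$. Let $G$ be a locally
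compact second countable group and let $T=(T_g)_{g\in G}$ be an ergodic measure
preserving action of $G$ on a standard probability space $(Y,\nu)$. A family
$\alpha$ of measurable maps $\alpha_\gamma:X\to G$, $\gamma\in\Gamma$, is a
{\it cocycle} if $\alpha_{\gamma\delta}(x)=\alpha_\gamma(\delta x)\alpha_\delta(x)$
a.e. It is {\it bounded} if each $\alpha_\gamma$ has relatively compact essential
range. The formula
$$
\gamma(x,y):=(\gamma x,T_{\alpha_\gamma(x)}y)
$$
defines an action $\Gamma_{\alpha,T}$ of $\Gamma$ on $(X\times Y,\mu\times\nu)$,
the {\it skew product with fiber} $T$. We use the following terminology.
\roster
\item"---" A $\Gamma$-action is {\it Bernoulli} if it is isomorphic to the shift
on the $\Gamma$-th power of a nontrivial standard probability space.
\item"---" A $\Gamma$-action has {\it completely positive entropy} (CPE) if all
its nontrivial factors have positive entropy. For $\Gamma=\Bbb Z$ this is the
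$K$-property.
\item"---" $T$ is {\it distal} if it is obtained from the one point action by a
countable transfinite sequence of isometric extensions and inverse limits.
\endroster

Suppose that $\Gamma=\Bbb Z$ and that the base is a Bernoulli shift. Rudolph
\cite{Ru1} proved that each weakly mixing isometric extension of the base is
Bernoulli. Consequently, the $K$-property and the Bernoulli property are
equivalent for skew products with a distal fiber. Are there any other fibers for
which this is true?

Several classes of fibers are known to fail. Non-Bernoulli $K$ skew products were
obtained from fibers which are not loosely Bernoulli by Feldman \cite{Fe} and
Katok \cite{Kat}, from fibers of positive entropy by Kalikow \cite{Kal} and
Rudolph \cite{Ru2}, and from certain Kochergin flows by Kanigowski, Rodriguez
Hertz and Vinhage \cite{KRV}. Each of these arguments relies on a special
property of the fiber. On the other hand, Dong and Kanigowski \cite{DoKa} found
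weakly mixing fibers giving Bernoulli skew products for a class of H\"older
cocycles, and a generic extension of a Bernoulli shift is Bernoulli \cite{AGTW}.
We answer the question for all fibers.

\proclaim{Theorem 0.1} Let $G$ be compactly generated. Fix a Bernoulli
$\Bbb Z$-action of finite entropy as the base. The following are equivalent.
\roster
\item"(i)" $T$ is distal.
\item"(ii)" Every weakly mixing skew product with fiber $T$ is Bernoulli.
\item"(iii)" Every $K$ skew product with fiber $T$ and a bounded cocycle is
Bernoulli.
\item"(iv)" All $K$ skew products with fiber $T$ and a bounded cocycle are
factors of a single ergodic transformation.
\endroster
\endproclaim

The implication (i)$\Rightarrow$(ii) is due to Rudolph. The new implications
(iii)$\Rightarrow$(i) and (iv)$\Rightarrow$(i) come from the next theorem, in
which $\Gamma$ is any countably infinite amenable group.

\proclaim{Theorem 0.2} Let the action of $\Gamma$ on $X$ be Bernoulli. Let $G$ be
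a countable group with a symmetric generating set $S$, and suppose that $T$ is not
distal. Then for each finite subset $\Sigma\subset\Gamma$ and each ergodic
$\Gamma$-action on a standard probability space $(\Omega,\Bbb P)$, there is a
$G$-valued cocycle $\alpha$ such that
\roster
\item"(i)" the $S$-word length of $\alpha_\gamma$ is essentially bounded for each
$\gamma\in\Gamma$, and $\alpha_\sigma(x)\in S\cup\{1\}$ a.e\. for each
$\sigma\in\Sigma$,
\item"(ii)" $\Gamma_{\alpha,T}$ is CPE and has the same entropy as the base,
\item"(iii)" $\Gamma_{\alpha,T}$ is not a factor of the action on $\Omega$.
\endroster
\endproclaim

Every Bernoulli action is a factor of the shift on $[0,1]^\Gamma$. Hence for this
choice of $\Omega$, the skew product is not Bernoulli. For instance, let $T$ be
any non-distal ergodic transformation; it may be rigid and of rank one. Then for
each Bernoulli shift $B$, there is a function $\varphi$ with values in
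$\{-1,0,1\}$ such that $(x,y)\mapsto(Bx,T^{\varphi(x)}y)$ is $K$ but not
Bernoulli.

The cocycle is a limit of coboundaries, each differing from the previous one on a
set of small measure. This way of constructing bounded cocycles was used by
Aaronson and Weiss \cite{AaWe} and, for amenable groups, by Danilenko \cite{Da}.
Our successive corrections depend on independent Bernoulli factors of the base.
This produces a decreasing sequence of factors of the skew product with trivial
intersection, and CPE follows. Relative weak mixing lets us attach to each fiber
point a binary tree with almost independent labels, which can be approximately
recovered from an orbit name. The distance between labelled trees and the
counting estimate for it are Vershik's \cite{Ve}. Our use of very long averages
to compare with $\Omega$ is akin to his lacunary isomorphism theorem. Heicklen
and Hoffman \cite{HeHo} applied his theory to the $[T,T^{-1}]$ endomorphism.
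Boundedness is achieved within the cohomology class, by a Lipschitz extension in
a Cayley tree.

We give two applications. Non-Bernoulli CPE actions were constructed in
\cite{DGRS} for amenable groups with an element of infinite order. No such
element is needed here.

\proclaim{Corollary 0.3} Let $0<h\le\infty$. No ergodic $\Gamma$-action has all
CPE $\Gamma$-actions of entropy $h$ among its factors. In particular, these
actions fall into uncountably many isomorphism classes.
\endproclaim

\proclaim{Corollary 0.4} Let $B$ be a hyperbolic automorphism of $\Bbb T^2$ with
Haar measure. An ergodic flow $(T_t)_{t\in\Bbb R}$ is non-distal if and only if
there is a continuous $\varphi:\Bbb T^2\to\Bbb R$ such that
$(x,y)\mapsto(Bx,T_{\varphi(x)}y)$ is $K$ but not Bernoulli.
\endproclaim

We obtain no modulus of continuity for $\varphi$, and we do not address Rudolph's
implication for groups other than $\Bbb Z$.

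\head 1. Bernoulli actions, distal actions and labelled trees
\endhead

\subhead Bernoulli actions of amenable groups\endsubhead
Cocycles $\alpha$ and $c$ are {\it cohomologous} if
$\alpha_\gamma(x)=r(\gamma x)^{-1}c_\gamma(x)r(x)$ for a measurable $r:X\to G$.
In this case $\Gamma_{\alpha,T}$ and $\Gamma_{c,T}$ are isomorphic. Bernoulli
actions are free, mixing and CPE. We need four more facts.
\roster
\item"(Fa1)" Bernoulli actions of equal entropy are isomorphic \cite{OrWe}.
Hence every Bernoulli action is the direct product of an infinite sequence of
Bernoulli actions.
\item"(Fa2)" For a Bernoulli action on $X$, a finite set $E\subset\Gamma$ and
$\epsilon>0$, there is $b:X\to\{0,1\}$ of mean $\frac12$ such that, off a set of
measure less than $\epsilon$, we have $b(\gamma x)=b(x)$ for all $\gamma\in E$.
\item"(Fa3)" The Pinsker algebra of the direct product of a Bernoulli action and
a free ergodic action is contained in the $\sigma$-algebra of the second factor
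\cite{GTW}.
\item"(Fa4)" If $(F_m)$ is a F{\o}lner sequence then the entropy of
$\Gamma_{c,T}$ is the sum of the entropy of the base and
$$
\sup_{\Cal P}\lim_{m\to\infty}\frac1{\#F_m}\int_X
H_\nu\bigg(\bigvee_{\gamma\in F_m}T_{c_\gamma(x)}^{-1}\Cal P\bigg)\,d\mu(x),
$$
where $\Cal P$ runs over the finite partitions of $Y$ \cite{WaZh}.
\endroster
To see (Fa2), use \cite{CFW} to find a finite subrelation of the orbit relation
containing all pairs $(\gamma x,x)$, $\gamma\in E$, for $x$ off a set of measure
less than $\epsilon$. Its invariant sets form a nonatomic $\sigma$-algebra, so one
of them has measure $\frac12$.

\subhead Distal actions\endsubhead
Let $\pi:(Y,\nu)\to(Y_0,\nu_0)$ be a factor of $T$. We denote the action on $Y_0$
also by $T$ and disintegrate $\nu=\int\nu_w\,d\nu_0(w)$. The {\it relative
square} over $\pi$ is the diagonal action on $Y\times Y$ with the measure
$\widetilde\nu:=\int\nu_w\times\nu_w\,d\nu_0(w)$. The factor is {\it proper} if
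$\pi$ is not an isomorphism.
\roster
\item"(Fa5)" An ergodic action is non-distal if and only if it has a proper
factor over which the relative square is ergodic (\cite{Fu}, \cite{Zi}).
\item"(Fa6)" For $\Gamma=\Bbb Z$, a weakly mixing isometric extension of a
Bernoulli action of finite entropy is Bernoulli \cite{Ru1}, and an inverse limit
of a sequence of Bernoulli actions is Bernoulli \cite{Or}.
\endroster
For a factor as in (Fa5), the diagonal of $Y\times Y$ is invariant and not
$\widetilde\nu$-conull. Hence it is null, i.e\. almost all $\nu_w$ are nonatomic.

\subhead Labelled binary trees\endsubhead
Let $W_0:=\{1,\dots,64\}$ and $W_m:=W_{m-1}\times W_{m-1}$. An element
$\zeta=(\zeta^0,\zeta^1)$ of $W_m$ is a labelling of the $N:=2^m$ leaves of the
binary tree of depth $m$. Let $h_m$ be the normalized Hamming metric on $W_m$.
Following \cite{Ve}, we let $\rho_m(\zeta,\zeta')$ be the minimum of
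$h_m(\zeta,g\zeta')$ over the $2^{N-1}$ automorphisms $g$ of the tree. Then
$\rho_m$ is a pseudometric, $\rho_m\le h_m\le1$ and
$$
2\rho_m(\zeta,\zeta')=\min_{j=0,1}\big(\rho_{m-1}(\zeta^0,{\zeta'}^{j})+
\rho_{m-1}(\zeta^1,{\zeta'}^{1-j})\big).\tag1-1
$$
Let $\lambda_m$ be the uniform distribution on $W_m$. For a fixed $g$ and
independent uniform $\zeta,\zeta'$, the probability that $\zeta$ and $g\zeta'$
agree on at least $N/2$ leaves is at most $2^N64^{-N/2}=4^{-N}$. Summing over
$g$, we see that $\rho_m\le\frac12$ with probability at most
$2^{-N-1}\le\frac14$. Therefore
$$
\int\rho_m\,d(\lambda_m\times\lambda_m)\ge\frac38\qquad\text{for all }m\ge0.
\tag1-2
$$

For probabilities $\kappa,\kappa'$ on $W_m$, let $\overline d(\kappa,\kappa')$ be
the least mean value of $h_m$ over their couplings. This metric is convex and does
not exceed the total variation distance
$\|\kappa-\kappa'\|:=\frac12\sum_\zeta|\kappa(\zeta)-\kappa'(\zeta)|$. Taking a
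product of couplings, we also get
$$
\overline d(\kappa\times\kappa',\lambda_{m+1})\le
\tfrac12\big(\overline d(\kappa,\lambda_m)+\overline d(\kappa',\lambda_m)\big).
\tag1-3
$$

\head 2. Auxiliary lemmas
\endhead

In this section $G$ is countable, $T$ is non-distal and $\pi$ is a factor given
by (Fa5). All $L^2$-spaces are real, and $L^2_0$ denotes the subspace of functions
with zero mean. From now on, $\epsilon_m:=2^{-m}/100$ for $m\ge1$.

\proclaim{Lemma 2.1} Let $\xi$ be a measurable map from $Y$ to a finite set $I$,
$\phi\in L_0^2(\nu)$ and $\epsilon>0$. Then there is $a\in G$ such that
$\|\frac12(\phi+\phi\circ T_a)\|_2^2\le\frac34\|\phi\|_2^2$ and
$$
\int_{Y_0}\big\|(\xi,\xi\circ T_a)_*\nu_w-\xi_*\nu_w\times\xi_*\nu_{T_aw}\big\|
\,d\nu_0(w)<\epsilon.\tag2-1
$$
\endproclaim

\demo{Proof} We may assume that $\|\phi\|_2=1$. For $i\in I$, let
$q_i(y):=1_{\{\xi=i\}}(y)-\nu_{\pi(y)}(\xi=i)$, and put
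$\Xi(y,y'):=\sum_iq_i(y)q_i(y')$. Then $\Xi\in L_0^2(\widetilde\nu)$ and
$$
M(a):=\langle\Xi\circ(T_a\times T_a),\Xi\rangle=
\sum_{i,j\in I}\int_{Y_0}\bigg(\int_Yq_i\cdot q_j\circ T_a\,d\nu_w\bigg)^2
d\nu_0(w).
$$
The inner integral equals
$\nu_w(\xi=i,\ \xi\circ T_a=j)-\nu_w(\xi=i)\,\nu_{T_aw}(\xi=j)$. By the
Cauchy--Schwarz inequality, the left-hand side of \thetag{2-1} is at most
$\#I\cdot\sqrt{M(a)}$.

The representation of $G$ on $L_0^2(\nu)\oplus L_0^2(\widetilde\nu)$ has no
nonzero invariant vectors. The shortest vector in the closed convex hull of an
orbit is invariant, so each such hull contains $0$. Apply this to
$\phi\oplus\sqrt C\,\Xi$, where $C>0$. We obtain $a\in G$ with
$$
\langle\phi\circ T_a,\phi\rangle+CM(a)<\tfrac12.
$$
Since $M(a)\ge0$, we have $\langle\phi\circ T_a,\phi\rangle<\frac12$, which gives
the first claim. Since $\langle\phi\circ T_a,\phi\rangle\ge-1$, we have
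$M(a)<\frac3{2C}$, which gives \thetag{2-1} if $C$ is large.
\qed
\enddemo

Given a measurable map $\xi_0:Y\to W_0$ and a sequence $(a_m)_{m\ge1}$ in $G$, we
define maps $\xi_m:Y\to W_m$ and contractions $P_m$ of $L^2(\nu)$ by
$$
\xi_m:=(\xi_{m-1},\xi_{m-1}\circ T_{a_m}),\qquad
P_m\phi:=\tfrac12(\phi+\phi\circ T_{a_m}).
$$

\proclaim{Lemma 2.2} One can choose $\xi_0$ and $(a_m)_{m\ge1}$ so that
\roster
\item"(a)" $P_m\cdots P_{k+1}\phi\to\int\phi\,d\nu$ in $L^2(\nu)$ as
$m\to\infty$, for all $k\ge0$ and $\phi\in L^2(\nu)$,
\item"(b)" $\iint\rho_m(\xi_m(y),\xi_m(y'))\,d\nu(y)\,d\nu(y')>0.35$ for all $m$.
\endroster
\endproclaim

\demo{Proof} As the measures $\nu_w$ are nonatomic, there is $\xi_0$ with
$(\xi_0)_*\nu_w=\lambda_0$ for a.e\. $w$. Fix a countable dense set
$\Cal D\subset L_0^2(\nu)$. Take a sequence $(k_m,\phi_m)_{m\ge1}$ with $k_m<m$
which visits every element of $\{0,1,\dots\}\times\Cal D$ infinitely often. When
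$a_1,\dots,a_{m-1}$ are chosen, we get $a_m$ from Lemma~2.1 applied to
$\xi_{m-1}$, $P_{m-1}\cdots P_{k_m+1}\phi_m$ and $\epsilon_m$. (An empty product
is the identity.)

For $\phi\in\Cal D$, the sequence $\|P_m\cdots P_{k+1}\phi\|_2^2$ is nonincreasing
in $m$ and is multiplied by at most $\frac34$ infinitely many times. Hence it
tends to $0$, and (a) follows by density.

Let $\kappa_{m,w}:=(\xi_m)_*\nu_w$ and
$s_m:=\int\overline d(\kappa_{m,w},\lambda_m)\,d\nu_0(w)$. Then $s_0=0$. By
\thetag{2-1}, \thetag{1-3} and the invariance of $\nu_0$,
$$
s_m\le\epsilon_m+\int\overline d(\kappa_{m-1,w}\times\kappa_{m-1,T_{a_m}w},
\lambda_m)\,d\nu_0(w)\le\epsilon_m+s_{m-1}.
$$
By convexity, $\overline d((\xi_m)_*\nu,\lambda_m)\le s_m<0.01$. Since $\rho_m$ is
a pseudometric dominated by $h_m$, the integral in (b) differs from the integral
in \thetag{1-2} by less than $0.02$.
\qed
\enddemo

A function $\ell:\Gamma\to[0,\infty)$ is a {\it length function} if $\ell(1)=0$,
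$\ell(\gamma^{-1})=\ell(\gamma)$ and
$\ell(\gamma\delta)\le\ell(\gamma)+\ell(\delta)$. We write $|g|$ for the word
length in a free group.

\proclaim{Lemma 2.3} Let $\Gamma$ act ergodically on $X$, let $\ell$ be a length
function and let $c$ be a cocycle with values in a countable free group $\Bbb F$.
Suppose that there is a set $A$ of positive measure such that
$|c_\gamma(x)|\le\ell(\gamma)$ whenever $x,\gamma x\in A$. Then $c$ is
cohomologous to a cocycle $\alpha$ with $|\alpha_\gamma(x)|\le2\ell(\gamma)+1$ a.e\.
for each $\gamma\in\Gamma$.
\endproclaim

\demo{Proof} Let $(\Cal T,d)$ be the Cayley tree of $\Bbb F$ whose edges are unit
segments. It is a complete separable metric space, $\Bbb F$ acts on it
isometrically from the left, and $d(g,g')=|g^{-1}g'|$ for vertices $g,g'$. For
$p\in\Cal T$, let
$$
\Phi_x(p):=\sup\{d(p,c_\gamma(x)^{-1})-\ell(\gamma)\mid\gamma x\in A\}.
$$
For a.e\. $x$, there is $\delta$ with $\delta x\in A$, and then
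$\Phi_x\ge-\ell(\delta)$. If also $\gamma x\in A$ then
$$
d(c_\gamma(x)^{-1},c_\delta(x)^{-1})=|c_{\gamma\delta^{-1}}(\delta x)|
\le\ell(\gamma)+\ell(\delta).
$$
Thus $\Phi_x(c_\delta(x)^{-1})\le\ell(\delta)$. Hence $\Phi_x$ is finite,
1-Lipschitz and bounded below.

If $o$ is the midpoint of a segment $[p,p']$ in a tree then
$d(o,q)=\max(d(p,q),d(p',q))-\frac12d(p,p')$ for every $q$. Evaluating $\Phi_x$
at $o$, we obtain
$$
\tfrac12d(p,p')\le\max(\Phi_x(p),\Phi_x(p'))-\inf\Phi_x.
$$
So each minimizing sequence for $\Phi_x$ is Cauchy, and $\Phi_x$ has a unique
minimum point $p(x)$. It depends measurably on $x$, because a minimizing sequence
can be selected measurably from a countable dense set. Moreover,
$$
\Phi_x(p)\ge\Phi_x(p(x))+\tfrac12d(p,p(x))\qquad\text{for all }p.\tag2-2
$$

By the cocycle identity, $\Phi_{\gamma x}(c_\gamma(x)p)$ is the supremum of
$d(p,c_{\delta\gamma}(x)^{-1})-\ell(\delta)$ over all $\delta$ with
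$\delta\gamma x\in A$. Therefore
$$
|\Phi_{\gamma x}(c_\gamma(x)p)-\Phi_x(p)|\le\ell(\gamma)
\qquad\text{for all }p.\tag2-3
$$
Write \thetag{2-2} for $\Phi_x$ at $c_\gamma(x)^{-1}p(\gamma x)$ and for
$\Phi_{\gamma x}$ at $c_\gamma(x)p(x)$. Adding the two inequalities and using
\thetag{2-3} twice, we get $d(c_\gamma(x)p(x),p(\gamma x))\le2\ell(\gamma)$. Now
choose measurably a vertex $r(x)$ with $d(r(x),p(x))\le\frac12$ and put
$\alpha_\gamma(x):=r(\gamma x)^{-1}c_\gamma(x)r(x)$.
\qed
\enddemo

\head 3. Proof of the main results
\endhead

\demo{Proof of Theorem~\rom{0.2}}
We may replace $G$ by the free group on the set $S$, acting on $Y$ through its
natural map onto $G$. Indeed, this map does not increase word length, and
composing a cocycle with it does not change the skew product.

{\it Step 1. Construction of the cocycle.}
By (Fa1), we may assume that $X=\prod_{m\ge1}X_m$ is a product of Bernoulli
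actions. We write $x=(x_m)_{m\ge1}$. Fix the following objects:
\roster
\item"---" $\xi_0$ and $(a_m)$ as in Lemma~2.2;
\item"---" a length function $\ell$ with finite balls such that $\ell<\frac12$ on
$\Sigma$;
\item"---" a sequence of measurable maps $\psi_m:\Omega\to W_0$ which is dense for
convergence in measure and in which each term is repeated infinitely often.
\endroster
To obtain $\ell$, give weight $\frac13$ to the elements of
$\Sigma\cup\Sigma^{-1}$, give weights $1,2,3,\dots$ to the remaining pairs
$\{\gamma,\gamma^{-1}\}$, and take the weighted word length. Let
$R_m:=m+2\sum_{j\le m}|a_j|$.

We construct inductively finite sets $E_m,F_m\subset\Gamma$ and functions
$b_m:X\to\{0,1\}$. Let $E_m$ be any finite set containing
$\{\gamma\mid\ell(\gamma)\le R_m\}$ and $F_1\cup\dots\cup F_{m-1}$. By (Fa2),
there is $b_m$ of mean $\frac12$, depending only on $x_m$, such that the set
$$
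A_m:=\{x\mid b_m(\gamma x)=b_m(x)\text{ for all }\gamma\in E_m\}
$$
has measure greater than $1-\epsilon_m$. Consider the finitely valued map
$$
N_m(\omega):=(\psi_m(\delta\omega))_{\delta\in F_1\cdots F_{m-1}},
\qquad\omega\in\Omega.
$$
By the mean ergodic theorem for $X$ and for $\Omega$, we can take $F_m$ so far
along a fixed F{\o}lner sequence that $\#F_m\ge4^m$ and
\roster
\item"(C1)" $\big|\frac1{\#F_m}\sum_{\gamma\in F_m}b_m(\gamma x)-\frac12\big|
<\epsilon_m$ off a set of measure less than $\epsilon_m$,
\item"(C2)" for all $\omega$ in a set $\Omega_m$ with
$\Bbb P(\Omega_m)>1-\frac1m$, the empirical distribution of
$(N_m(\gamma\omega))_{\gamma\in F_m}$ is within $\frac1m$ of $(N_m)_*\Bbb P$ in
total variation.
\endroster

Now put
$$
f_m(x):=a_1^{b_1(x)}\cdots a_m^{b_m(x)},\qquad
c_\gamma(x):=\lim_{m\to\infty}f_m(\gamma x)f_m(x)^{-1},
$$
with $f_0:=1$. Each $\gamma$ belongs to $E_m$ for all large $m$. By the
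Borel--Cantelli lemma, a.e\. $x$ belongs to $A_m$ for all large $m$. Hence the
sequence under the limit is eventually constant, and $c$ is a cocycle. More
precisely,
$$
c_\gamma(x)=f_m(\gamma x)f_m(x)^{-1}\quad\text{if }b_k(\gamma x)=b_k(x)
\text{ for all }k>m.\tag3-1
$$

The set $A:=\bigcap_mA_m$ has positive measure. Let $x\in A$ and
$c_\gamma(x)\ne1$, and let $m$ be the largest index with $b_m(\gamma x)\ne b_m(x)$.
Then $\gamma\notin E_m$, so $|c_\gamma(x)|\le R_m<\ell(\gamma)$ by \thetag{3-1}.
Lemma~2.3 gives a cocycle $\alpha$ cohomologous to $c$ with
$|\alpha_\gamma|\le2\ell(\gamma)+1$. This bound is less than $2$ on $\Sigma$, so
(i) holds. It remains to verify (ii) and (iii) for the action $\Gamma_{c,T}$ on
$Z:=X\times Y$.

{\it Step 2. Entropy.}
For $z=(x,y)\in Z$, let $v_m(z):=T_{f_m(x)}^{-1}y$. The map $z\mapsto(x,v_m(z))$
preserves $\mu\times\nu$, and
$$
v_{m-1}(z)=T_{a_m}^{b_m(x)}v_m(z).\tag3-2
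$$
Denote by $\goth F_m$ the $\sigma$-algebra generated by $v_m$ and $(x_k)_{k>m}$.
By \thetag{3-2}, $\goth F_m\subset\goth F_{m-1}$. We have
$v_m(\gamma z)=T_gv_m(z)$ with $g=f_m(\gamma x)^{-1}c_\gamma(x)f_m(x)$, and for
fixed $\gamma$ this element depends only on $(x_k)_{k>m}$. Thus $\goth F_m$ is a
factor, and $\Gamma_{c,T}$ is the direct product of this factor with the Bernoulli
action on $X_1\times\dots\times X_m$.

We claim that $\bigcap_m\goth F_m$ is trivial. The $\sigma$-algebra generated by
$x_1,\dots,x_k,v_k$ is the one generated by $x_1,\dots,x_k,y$. Hence the functions
$H(z)=u(x_1,\dots,x_k)\phi(v_k(z))$, with $k\ge1$ and $u,\phi$ bounded, span a
dense subspace of $L^2(Z)$. For $m>k$, the coordinates $x_1,\dots,x_m$ and
$\goth F_m$ are jointly independent. So \thetag{3-2} and Lemma~2.2(a) yield
$$
\Bbb E(H\mid\goth F_m)=\bigg(\int u\,d\mu\bigg)\,(P_m\cdots P_{k+1}\phi)\circ v_m
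\longrightarrow\int H\,d(\mu\times\nu),
$$
and the claim follows.

As Bernoulli actions are mixing, the product decomposition shows that each
invariant set lies in every $\goth F_m$. Hence $\Gamma_{c,T}$ is ergodic. The
factor $\goth F_m$ is then ergodic, and it is free because it extends $X_{m+1}$.
By (Fa3), the Pinsker algebra of $\Gamma_{c,T}$ lies in every $\goth F_m$.
Therefore $\Gamma_{c,T}$ is CPE.

Call $x$ {\it $m$-good} if it satisfies the inequality in (C1) and belongs to
$A_k$ for all $k>m$. The set $D_m$ of the remaining points has measure less than
$2\epsilon_m$. If $x$ is $m$-good then \thetag{3-1} applies to every
$\gamma\in F_m$. In particular, $c_\gamma(x)$ takes at most $2^m$ values as
$\gamma$ runs over $F_m$. So the normalized integral in (Fa4) is at most
$(2^{-m}+2\epsilon_m)\log\#\Cal P$. This completes the proof of (ii).

{\it Step 3. Recovering the labelled trees.}
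Let $\eta_m:=\xi_m\circ v_m:Z\to W_m$. If $z=(x,y)$ with $x$ being $m$-good and
$\gamma\in F_m$ then $v_m(\gamma z)=v_m(z)$. By \thetag{3-2},
$$
\eta_{m-1}(\gamma z)=\eta_m(z)^{b_m(\gamma x)},\tag3-3
$$
where the superscript indicates one of the two halves of $\eta_m(z)$. Put
$d_0(z,z'):=\rho_0(\eta_0(z),\eta_0(z'))$, $e_0:=0$ and
$$
\align
d_m(z,z')&:=\frac1{\#F_m}\sum_{\gamma\in F_m}d_{m-1}(\gamma z,\gamma z'),\\
e_m(z)&:=\frac1{\#F_m}\sum_{\gamma\in F_m}e_{m-1}(\gamma z)+1_{D_m}(x)+2\epsilon_m.
\endalign
$$
Then $\int e_m\,d(\mu\times\nu)\le4\sum_{j\le m}\epsilon_j<0.04$. We claim that
for all $m\ge1$, all $z=(x,y)$ and $z'=(x',y')$ in an invariant conull set and all
permutations $\tau$ of $F_m$,
$$
\frac1{\#F_m}\sum_{\gamma\in F_m}d_{m-1}(\gamma z,\tau(\gamma)z')\ge
\rho_m(\eta_m(z),\eta_m(z'))-e_m(z)-e_m(z').\tag3-4
$$

We argue by induction. We know that
$$
d_{m-1}(z,z')\ge\rho_{m-1}(\eta_{m-1}(z),\eta_{m-1}(z'))-e_{m-1}(z)-e_{m-1}(z').
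$$
This holds by definition if $m=1$, and otherwise it is the preceding case of
\thetag{3-4} with $\tau=\operatorname{id}$. Since $\tau$ does not change averages
over $F_m$, it is enough to show that
$$
J:=\frac1{\#F_m}\sum_{\gamma\in F_m}
\rho_{m-1}\big(\eta_{m-1}(\gamma z),\eta_{m-1}(\tau(\gamma)z')\big)
$$
is at least $\rho_m(\eta_m(z),\eta_m(z'))-1_{D_m}(x)-1_{D_m}(x')-4\epsilon_m$.
This is clear if $x$ or $x'$ lies in $D_m$, because $\rho_m\le1$.

Suppose that $x$ and $x'$ are $m$-good. Let $p_{ij}$ be the proportion of
$\gamma\in F_m$ with $b_m(\gamma x)=i$ and $b_m(\tau(\gamma)x')=j$. By (C1), the
row and column sums of $(p_{ij})$ are within $\epsilon_m$ of $\frac12$. Hence
$|p_{00}-p_{11}|<2\epsilon_m$ and $|p_{01}-p_{10}|<2\epsilon_m$. By \thetag{3-3}
and \thetag{1-1},
$$
\align
J&=\sum_{i,j}p_{ij}\,\rho_{m-1}(\eta_m(z)^i,\eta_m(z')^j)\\
&\ge2\big(\min(p_{00},p_{11})+\min(p_{01},p_{10})\big)\,
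\rho_m(\eta_m(z),\eta_m(z'))\\
&\ge(1-4\epsilon_m)\,\rho_m(\eta_m(z),\eta_m(z')).
\endalign
$$
Thus \thetag{3-4} is proved.

{\it Step 4. Comparison with $\Omega$.}
Suppose that there is a factor map $q:\Omega\to Z$. By the choice of $(\psi_m)$,
there is $m>100$ such that the set
$U:=\{\omega\mid\eta_0(q\omega)\ne\psi_m(\omega)\}$ has measure less than $0.1$.
Let $t(\omega)$ be the average of $1_U(\gamma_1\cdots\gamma_m\omega)$ over
$(\gamma_1,\dots,\gamma_m)\in F_1\times\dots\times F_m$. Then
$\int t\,d\Bbb P<0.1$.

Take $\omega,\omega'\in\Omega_m$. By (C2), there is a permutation $\tau$ of $F_m$
such that $N_m(\gamma\omega)=N_m(\tau(\gamma)\omega')$ for all $\gamma\in F_m$
outside a subset of proportion at most $\frac2m$. For $z=q\omega$ and
$z'=q\omega'$, the left-hand side of \thetag{3-4} is the proportion of
$(\gamma_1,\dots,\gamma_m)$ such that
$$
\eta_0(\gamma_1\cdots\gamma_{m-1}\gamma_mz)\ne
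\eta_0(\gamma_1\cdots\gamma_{m-1}\tau(\gamma_m)z').
$$
With $\psi_m$ in place of $\eta_0\circ q$, this proportion would be at most
$\frac2m$. Hence it is at most $\frac2m+t(\omega)+t(\omega')$. Consequently, a.e\.
on $\Omega_m\times\Omega_m$,
$$
\rho_m(\eta_m(q\omega),\eta_m(q\omega'))\le
\frac2m+t(\omega)+t(\omega')+e_m(q\omega)+e_m(q\omega').
$$
The complement of $\Omega_m\times\Omega_m$ has measure less than $\frac2m$, and
$v_m\circ q$ has distribution $\nu$. Integrating over $\Omega\times\Omega$ and
applying Lemma~2.2(b), we obtain
$$
0.35<\frac4m+0.2+0.08<0.32.
$$
This contradiction proves (iii).
\qed
\enddemo

\demo{Proof of Theorem~\rom{0.1}}
(i)$\Rightarrow$(ii). Let $(Y_\beta)$ be a tower of factors witnessing the
distality of $T$. The factors $X\times Y_\beta$ of the skew product form a tower
of isometric extensions and inverse limits over $X$. They are weakly mixing and
have the same entropy as the base. By (Fa6) and transfinite induction, they are
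all Bernoulli.

(ii)$\Rightarrow$(iii) holds because $K$-automorphisms are weakly mixing. For
(iii)$\Rightarrow$(iv), take the shift on $[0,1]^{\Bbb Z}$.

(iv)$\Rightarrow$(i). Suppose that $T$ is not distal and take a factor as in
(Fa5). Let $K\ni1$ be a compact symmetric generating subset of $G$, and let $S$ be
a countable symmetric dense subset of $K$. The subgroup $G_0$ generated by $S$ is
dense in $G$. By continuity of the Koopman representations, $T$ and its relative
square remain ergodic when restricted to $G_0$. Thus the $G_0$-action is
non-distal, and Theorem~0.2 applies to it with any ergodic transformation in the
role of $\Omega$. The resulting cocycle is bounded, since each of its components
takes values in a power of $K$. Hence (iv) fails.
\qed
\enddemo

\demo{Proof of Corollary~\rom{0.3}}
For the first claim, apply Theorem~0.2 to a Bernoulli base of entropy $h$ and a
nontrivial weakly mixing $\Bbb Z$-action $T$. The second claim follows because
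every countable family of ergodic actions has an ergodic joining.
\qed
\enddemo

\demo{Proof of Corollary~\rom{0.4}}
The automorphism $B$ is Bernoulli \cite{Kaz}. So the ``if'' part follows from
Theorem~0.1.

Conversely, let the flow be non-distal. Perform the construction of Step~1 for its
restriction to $\Bbb Q$, with $\Omega=[0,1]^{\Bbb Z}$, and denote the image of
$a_m$ in $\Bbb Q$ by $t_m$. We are free to require that
$E_m\supset\{0,\dots,n_m\}$, where $n_m>2^m|t_m|$ is an integer. The function
$c_1=\sum_mt_m(b_m\circ B-b_m)$ then determines a $K$ skew product which is not
Bernoulli.

By Lusin's theorem, there is a continuous $b_m':\Bbb T^2\to[0,1]$ with
$\mu(b_m'\ne b_m)<\epsilon_m/n_m$. Let
$w_m:=n_m^{-1}\sum_{i=0}^{n_m-1}b_m'\circ B^i$. Then
$\mu(w_m\ne b_m)<2\epsilon_m$ and $|t_m(w_m\circ B-w_m)|\le2^{-m}$. Hence
$$
\varphi:=\sum_mt_m(w_m\circ B-w_m)
$$
is continuous, and the sum $r:=\sum_mt_m(w_m-b_m)$ has finitely many nonzero terms
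at a.e\. point. Since $\varphi=c_1+r\circ B-r$, the functions $\varphi$ and $c_1$
determine isomorphic skew products.
\qed
\enddemo

\Refs
\widestnumber\key{AGTW}

\ref\key AaWe\by J. Aaronson and B. Weiss
\paper On the bounded cohomology of ergodic group actions
\jour J. Anal. Math.\vol 141\yr 2020\endref

\ref\key AGTW\by T. Austin, E. Glasner, J.-P. Thouvenot and B. Weiss
\paper An ergodic system is dominant exactly when it has positive entropy
\jour Ergodic Theory Dynam. Systems\vol 43\yr 2023\pages 3216--3230\endref

\ref\key CFW\by A. Connes, J. Feldman and B. Weiss
\paper An amenable equivalence relation is generated by a single transformation
\jour Ergodic Theory Dynam. Systems\vol 1\yr 1981\pages 431--450\endref

\ref\key Da\by A. I. Danilenko
\paper On the bounded cohomology for ergodic nonsingular actions of amenable groups
\paperinfo arXiv preprint\yr 2019\endref

\ref\key DoKa\by C. Dong and A. Kanigowski
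\paper Bernoulli property for certain skew products over hyperbolic systems
\jour Trans. Amer. Math. Soc.\vol 375\yr 2022\endref

\ref\key DGRS\by A. H. Dooley, V. Ya. Golodets, D. J. Rudolph and S. D. Sinel'shchikov
\paper Non-Bernoulli systems with completely positive entropy
\jour Ergodic Theory Dynam. Systems\vol 28\yr 2008\pages 87--124\endref

\ref\key Fe\by J. Feldman
\paper New $K$-automorphisms and a problem of Kakutani
\jour Israel J. Math.\vol 24\yr 1976\pages 16--38\endref

\ref\key Fu\by H. Furstenberg
\paper Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on
arithmetic progressions
\jour J. Analyse Math.\vol 31\yr 1977\pages 204--256\endref

\ref\key GTW\by E. Glasner, J.-P. Thouvenot and B. Weiss
\paper Entropy theory without a past
\jour Ergodic Theory Dynam. Systems\vol 20\yr 2000\pages 1355--1370\endref

\ref\key HeHo\by D. Heicklen and C. Hoffman
\paper $[T,T^{-1}]$ is not standard
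\jour Ergodic Theory Dynam. Systems\vol 18\yr 1998\pages 875--878\endref

\ref\key Kal\by S. Kalikow
\paper $T,T^{-1}$ transformation is not loosely Bernoulli
\jour Ann. of Math.\vol 115\yr 1982\pages 393--409\endref

\ref\key KRV\by A. Kanigowski, F. Rodriguez Hertz and K. Vinhage
\paper On the non-equivalence of the Bernoulli and $K$ properties in dimension four
\jour J. Mod. Dyn.\vol 13\yr 2018\pages 221--250\endref

\ref\key Kat\by A. Katok
\paper Smooth non-Bernoulli $K$-automorphisms
\jour Invent. Math.\vol 61\yr 1980\pages 291--299\endref

\ref\key Kaz\by Y. Katznelson
\paper Ergodic automorphisms of $T^n$ are Bernoulli shifts
\jour Israel J. Math.\vol 10\yr 1971\pages 186--195\endref

\ref\key Or\by D. S. Ornstein
\book Ergodic theory, randomness, and dynamical systems
\publ Yale University Press\yr 1974\endref

\ref\key OrWe\by D. S. Ornstein and B. Weiss
\paper Entropy and isomorphism theorems for actions of amenable groups
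\jour J. Analyse Math.\vol 48\yr 1987\pages 1--141\endref

\ref\key Ru1\by D. J. Rudolph
\paper Classifying the isometric extensions of a Bernoulli shift
\jour J. Analyse Math.\vol 34\yr 1978\pages 36--60\endref

\ref\key Ru2\bysame
\paper Asymptotically Brownian skew products give non-loosely Bernoulli
$K$-automorphisms
\jour Invent. Math.\vol 91\yr 1988\pages 105--128\endref

\ref\key Ve\by A. M. Vershik
\paper Theory of decreasing sequences of measurable partitions
\jour St. Petersburg Math. J.\vol 6\yr 1995\pages 705--761\endref

\ref\key WaZh\by T. Ward and Q. Zhang
\paper The Abramov--Rokhlin entropy addition formula for amenable group actions
\jour Monatsh. Math.\vol 114\yr 1992\pages 317--329\endref

\ref\key Zi\by R. J. Zimmer
\paper Ergodic actions with generalized discrete spectrum
\jour Illinois J. Math.\vol 20\yr 1976\pages 555--588\endref

\endRefs
\enddocument
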